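\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,microtype,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{fact}{Fact}

\newcommand*\N{\mathbb{N}}
\newcommand*\R{\mathbb{R}}
\newcommand*\Q{\mathbb{Q}}
\newcommand*\K{\mathbb{K}}
\newcommand*\T{\mathbb{T}}
\newcommand*\D{\mathbb{D}}
\newcommand*\E{\mathbb{E}}
\newcommand*\Nn{\mathrm{N}}
\newcommand*\dd{\mathrm{d}}
\newcommand*\OO{\mathcal{O}}
\newcommand*\cS{\mathcal{S}}
\newcommand*\cN{\mathcal{N}}
\newcommand*\cD{\mathcal{D}}
\newcommand*\cE{\mathcal{E}}
\newcommand*\cV{\mathcal{V}}
\newcommand*\bG{\mathbf{G}}
\newcommand*\bH{\mathbf{H}}
\newcommand*\fm{\mathfrak{m}}
\newcommand*\fa{\mathfrak{a}}
\newcommand*\fe{\mathfrak{e}}
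\newcommand*\fg{\mathfrak{g}}
\newcommand*\fk{\mathfrak{k}}
\newcommand*\fl{\mathfrak{l}}
\newcommand*\eps{\varepsilon}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\title{Metric approximate subgroups come from Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a symmetric subset of a group with a bi-invariant metric. Suppose that, at one scale $r$, the discretisation number of $X^9$ is at most $k$ times the discretisation number of $X$ at a fixed multiple of $r$. We show that, at that same scale, a large part of $X$ is a copy of a compact piece of a Lie group whose dimension is bounded in terms of $k$. Nothing is assumed about other scales. We deduce that, if a cancellative binary operation is associative on a positive proportion of triples, then a positive proportion of its multiplication table is obtained by rounding in a Lie group of bounded dimension. Thus the abstract metric group in the theorem of Gowers and Long can always be replaced by a Lie group.
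\end{abstract}

\maketitle

\section*{Introduction}

Up to commensurability, a finite approximate subgroup is finite-by-nilpotent. This is the theorem of Breuillard, Green and Tao \cite{BGT}, whose proof starts from Hrushovski's Lie model theorem \cite{Hru12}. When the ambient group has a metric, one can follow Tao \cite{Tao} and replace the cardinality of a set $X$ by its \emph{discretisation number} $\Nn_r(X)$, the largest size of an $r$-separated subset. New examples then appear, such as a ball in a Lie group observed at a fine resolution. One expects that Lie groups, possibly with many components, account for all of them. We prove that they do.

The first step was taken by Hrushovski and Rodr\'{\i}guez Fanlo \cite{HR}. They assume that $\Nn_{r_i}(X^9)\leq k\cdot\Nn_{9r_i}(X)$ for a growing number of scales $r_i$, and they find a Lie model of the ultraproduct. Such a model sees $X$ only through a bounded number of large cells, so it does not describe the multiplication at the scales $r_i$ themselves. They also point to the work of Gowers and Long \cite{GL}, who showed that a partially associative operation is approximately modelled in an abstract metric group, and they ask under what conditions that group can be taken to be a Lie group. Some approximation is unavoidable here: Green \cite{Green} proved that rounding to a net of $\mathrm{SO}(3)$ has no large part in common with a group operation.

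We first describe the models. A \emph{Lie piece of complexity $C$} is a pair $(\Gamma,U)$ such that
\begin{enumerate}[label={(\roman*)}, wide]
\item $\Gamma$ is a Lie group of dimension at most $C$, with a left-invariant Riemannian metric whose structure constants in an orthonormal basis are at most $C$ (different components are at infinite distance),
\item $U$ is a compact $C$-approximate subgroup containing the unit ball $\D_1(1)$, and $g^{-1}\D_1(1)g\subseteq\D_C(1)$ for every $g\in U$, and
\item $\Gamma/\Gamma^\circ$ has a finite normal subgroup, contained in the image of $U$, with nilpotent quotient of step at most $C$.
\end{enumerate}

\begin{theo}[Metric structure theorem]\label{t:main}
There is an absolute constant $\Lambda$ such that, for every $k\in\N$, there is $C=C(k)$ with the following property. Let $G$ be a bi-invariant metric group, $X$ a symmetric subset and $r>0$. Assume that
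\[\Nn_r(X^9)\leq k\cdot\Nn_{\Lambda r}(X)<\infty.\]
Then, there are a Lie piece $(\Gamma,U)$ of complexity $C$ and a map $f\colon U^2\to X^4$ such that
\begin{enumerate}[label={\textnormal{(\arabic*)}}, wide]
\item $\dd(f(gg'),f(g)f(g'))\leq Cr$ for all $g,g'\in U$,
\item $\dd(f(g),f(g'))\leq Cr$ whenever $\dd(g,g')\leq 1$, and the preimage under $f$ of any ball of radius $r$ is covered by $C$ balls of radius $1$, and
\item $C$ translates of $\D_{Cr}(f(U))$ cover $X$, and $C^{-1}\Nn_r(X)\leq\Nn_1(U)\leq C\,\Nn_r(X)$.
\end{enumerate}
\end{theo}

So the unit scale of $\Gamma$ corresponds to the scale $r$ of $G$. Condition (iii) is the counterpart of the conclusion of \cite{BGT}, which we do not use.

A \emph{partial Latin square of order $n$} is a partial operation $\circ$ from $n$ rows and $n$ columns to $n$ labels which is injective in each variable. An \emph{octahedron} is an ordered pair of rectangles of cells with the same labels in corresponding corners. If a partial operation on $n$ points is injective in each variable and has $\eps n^3$ associative triples, then it has at least $\eps^4n^5$ octahedra \cite[Lemma 1.8]{GL}. Our second theorem says that the answer to the question of \cite{HR} is: always.

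\begin{theo}[Inverse theorem for associativity]\label{t:latin}
Fix $\eps>0$. There is $C=C(\eps)$ such that the following holds. For every partial Latin square of order $n$ with at least $\eps n^5$ octahedra there is a Lie piece $(\Gamma,U)$ of complexity $C$, with $\Nn_1(U)\leq Cn$, which has this property:

For every $b\geq 1$, there are a set of at least $C^{-b}n^2$ cells and maps $f_1,f_2,f_3$ from the rows, columns and labels of these cells to $U$, each sending distinct elements to points at distance more than $b$, such that for all these cells $(x,y)$
\[\dd\big(f_1(x)f_2(y),\,f_3(x\circ y)\big)\leq C.\]
\end{theo}

Dividing the metric by $b$ gives the normalisation of \cite{GL}. Note that $\Gamma$ does not depend on $b$. We also get the structure of the sets considered in the corollaries of \cite{HR}. Recall that a symmetric set $X$ is a \emph{$(k,r)$-metric approximate subgroup} if $k$ translates of $\D_r(X)$ cover $X^2$.

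\begin{coro}\label{c:growth}
Fix $k,K\in\N$. There are $C,m_0\in\N$ such that the following holds. Let $m\geq m_0$ and let $X$ be a $(k,2^{-m})$-metric approximate subgroup of a bi-invariant metric group with $\Nn_{2^{-m}}(X)\leq K^m\cdot\Nn_1(X)<\infty$. Then, the conclusion of Theorem \ref{t:main} holds for some $r\in[2^{-m},2^{-m/2}]$.
\end{coro}

The constants $C$ are ineffective, and we make no attempt to bring $\Lambda$ down to the value $9$ used in \cite{HR}. The metric on $\Gamma$ is only left-invariant; its behaviour on the right is controlled by (ii).

There are three difficulties. First, rounding errors accumulate, and a single scale gives no control on how fast. We avoid this by conditioning on a large random configuration. This produces an exact group of symmetries, and we can replace the errors by elements of a locally compact group, hence essentially by vectors of $\R^d$. Second, the Lie model has to be sharpened until it resolves the errors. We minimise the defect of an approximate homomorphism while letting the bracket of the target vary, and we show by averaging that a minimiser is as accurate as the errors allow. Third, the resulting bracket satisfies the Jacobi identity only approximately, and the compact kernel may contain circles twisted by a $3$-cocycle. We remove both obstructions by adding boundedly many dimensions.

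We now comment on earlier work. Rodr\'{\i}guez Fanlo and Wagner \cite{RFW} gave another proof of the theorem of \cite{HR} under weaker hypotheses, still involving infinitely many scales. Carolino \cite{Car} treated approximate subgroups of locally compact groups, and Hrushovski \cite{Hru20} constructed quasi-models for arbitrary approximate subgroups. Neither applies directly here, because the balls of $G$ need not be approximate subgroups. Riemannian models for approximately homogeneous relations appear in \cite{Hru24}. The product theorem of de Saxc\'e \cite{dS} concerns a fixed simple Lie group and has polynomial bounds; it does not follow from our results.

Several of our tools are borrowed. The conditioning argument is the pinning lemma (see \cite{RT}), and the sampling argument is that of Croot and Sisask \cite{CS}. Correction of approximate homomorphisms by averaging is due to Grove, Karcher and Ruh \cite{GKR} and to Kazhdan \cite{Kaz}; the idea of letting the model Lie algebra vary occurs in differential geometry \cite{GMR}. The arguments of Section \ref{s:circles} are in the spirit of Gleason's lemmas as used in \cite{BGT}. The injective module in Lemma \ref{l:lift} is a variant of those of linear systems theory \cite{Obe}, and Section \ref{s:ext} adapts classical arguments of Zassenhaus, Weil, Nomizu and van Est \cite{vE}.

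Sections \ref{s:sym} and \ref{s:rough} deal with the first difficulty. Section \ref{s:alg} contains the algebra that we need. In Section \ref{s:charts} we sharpen the Lie model, and in Section \ref{s:circles} we analyse its kernel. Section \ref{s:ext} is about extensions of Lie groups. Theorem \ref{t:main} is proved in Section \ref{s:main}, and the applications in Section \ref{s:app}.

\subsection*{Notations}
\begin{enumerate}[label={$\bullet$}, itemsep=2pt, wide]
\item Metrics may take the value $\infty$. We write $\D_r(Y)$ for the closed $r$-thickening of $Y$. An \emph{$r$-discretisation} of $Y$ is a largest subset whose points are at distance more than $r$. Symmetric sets contain $1$. We put $y^g=g^{-1}yg$ and $[g,y]=g^{-1}y^{-1}gy$.
\item We work in an $\aleph_1$-saturated nonstandard universe. The hyperreals are denoted by $\K$, the valuation ring of finite hyperreals by $\OO$, and its ideal of infinitesimals by $\fm$. The constants implied by $O(1)$, $\gtrsim$ and the word ``bounded'' are standard.
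\item A set is \emph{$\bigvee$-internal} if it is a countable union of internal sets. By saturation, an internal subset of such a union is covered by finitely many terms, a countable internal set is finite, and a $\bigvee$-internal relation which is total on an internal set has an internal selection.
\item Local groups are treated as germs: we shrink them when convenient, and we only form products all of whose partial products are small. The coboundary of inhomogeneous cochains is denoted by $\partial$.
\item We use Hyers' lemma: a map between finite-dimensional real vector spaces which is bounded on bounded sets and additive up to an error $C$ is within $C$ of a linear map.
\end{enumerate}

\section{Hidden symmetries}\label{s:sym}

In this section and the next, $G$, $X$ and $r$ are internal and satisfy the hypothesis of Theorem \ref{t:main} with $k$ standard. Put $n=\Nn_{\Lambda r}(X)$. We write $a\approx b$, and say that $a$ is \emph{near} $b$, when $\dd(a,b)$ is at most an absolute multiple of $r$. Only finitely many such multiples occur, and none depends on $\Lambda$. We take $\Lambda$ much larger than all of them.

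Fix a $\Lambda r$-discretisation $X_0$ of $X$ and an $r$-discretisation $\Omega$ of $X^8$. Write $[g]$ for a point of $\Omega$ nearest to $g$. If $P\subseteq\Omega$ lies in a ball of radius $\Lambda r/3$, then the products $xp$, for $x\in X_0$ and $p\in P$, are $r$-separated in $X^9$. Therefore
\begin{equation}\label{e:val}
|\Omega|\leq kn,\quad\text{and a ball of radius $\Lambda r/3$ contains at most $k$ points of $\Omega$.}
\end{equation}

A \emph{labelled space} is a hyperfinite set $\cV$, with the uniform probability, together with internal maps $\pos\colon\cV\to\Omega$ and $\kappa\colon\cV^2\to\mathrm{Prob}(\Omega)$ such that $\pos(u)$ is near $X^2$ and $\kappa(u,v)$ is supported near $\pos(u)^{-1}\pos(v)$. For an internal permutation $\sigma$ of $\cV$, put
\[\ell(\sigma)=\E_{u,v}\|\kappa(\sigma u,\sigma v)-\kappa(u,v)\|_1,\qquad\cS_\eps=\{\sigma:\ell(\sigma)\leq\eps\}.\]
The function $\ell$ is symmetric and subadditive. If the two measures above have a common point in their supports, then $\pos(\sigma u)\pos(u)^{-1}\approx\pos(\sigma v)\pos(v)^{-1}$. So, for $\sigma\in\cS_{1/10}$, we can choose $h(\sigma)\in X^4$ such that
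\[\pos(\sigma u)\approx h(\sigma)\pos(u)\quad\text{for all but a proportion $\ell(\sigma)$ of the points $u$.}\]
This determines $h(\sigma)$ up to $\approx$, and $h(\sigma\tau)\approx h(\sigma)h(\tau)$ whenever both sides are defined.

\begin{lem}\label{l:many}
There is a labelled space such that $\Nn_r(h(\cS_\eps))\gtrsim n$ for every standard $\eps\in(0,1/10)$.
\end{lem}

\begin{proof}
Let $g_1,g_2,\ldots$ be independent and uniform in $X_0$, and put $x_{ij}=[g_i^{-1}g_j]$. For a set $F$ of indices and $a\notin F$, write $x_F=(x_{ij})_{i,j\in F}$ and $x_{F,a}=(x_{ia})_{i\in F}$. By \eqref{e:val}, two labels of a triangle determine the third up to $k$ choices. Also, $g_i$ and $x_{ia}$ determine $g_a$. So, if $S\subseteq F$ have sizes $s\leq t$, the number
\[H(s,t)=\mathrm{Ent}(x_{S,a}\mid x_F)-\log n\]
lies in $[0,s\log k]$. It decreases with $t$. For $F'\supseteq F$ of size $t'$, the conditional mutual informations satisfy
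\begin{equation}\label{e:info}
\begin{aligned}
I(x_{S,a};x_{F'}\mid x_F)&=H(s,t)-H(s,t'),\\
I(x_{S,a};x_{S,b}\mid x_F)&\leq H(s,t)-H(s,t+1).
\end{aligned}
\end{equation}
By Pinsker's inequality, a small right-hand side means approximate conditional independence in total variation. For standard $s$, the sequence $\st H(s,t)$ converges as $t\to\infty$ in $\N$. By saturation, there are infinite $s^*\leq t^*$ such that $H(s,t^*)$ is infinitely close to this limit for every standard $s$, and $H(s^*,t^*)-H(s^*,t^*+1)$ is infinitesimal. Let $S^*$ and $F^*$ be the initial segments of these sizes.

For $u,v\in\Omega^S$, let $\kappa_S(u,v)$ be the empirical distribution of $([u_i^{-1}v_i])_{i\in S}$. Given $g_a$ and $g_b$, the variables $[x_{ia}^{-1}x_{ib}]$ are independent and identically distributed on at most $k$ points. Hence, if $S$ and $S'$ have size at least $s$,
\begin{equation}\label{e:lln}
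\E\|\kappa_S(x_{S,a},x_{S,b})-\kappa_{S'}(x_{S',a},x_{S',b})\|_1\leq 2\sqrt{k/s}.
\end{equation}

Fix a standard $\eta>0$. Take initial segments $S\subseteq F$ of standard sizes $s\leq t$, with $s$ large and then $t$ large. Let $\nu$ be the law of $x_{S^*,a}$ given $x_{F^*}$, and $\nu_0$ the law of $x_{S,a}$ given $x_F$. We claim that, with probability at least $1-\eta$, the array $x_{F^*}$ has the following two properties.
\begin{enumerate}[label={(\alph*)}, wide]
\item The marginal of $\nu$ on $\Omega^S$ is within $\eta$ of $\nu_0$, and $\kappa_{S^*}$ is within $\eta$ of $\kappa_S$ in $L^1(\nu\otimes\nu)$.
\item There are a probability $\nu_0'$ on $\Omega^S$ and $\gtrsim n$ elements $m\in\Omega$, each with a probability $\lambda_m$ on pairs $(u,u')\in\Omega^S\times\Omega^S$, such that: the marginals of $\lambda_m$ are within $\eta$ of $\nu_0$ and $\nu_0'$; on its support $u_1\approx mu_1'$; and $\kappa_S(u,v)$ is within $\eta$ of $\kappa_S(u',v')$ in $L^1(\lambda_m\otimes\lambda_m)$.
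\end{enumerate}
Property (a) follows from \eqref{e:info}, \eqref{e:lln} and the choice of $s^*,t^*$. For (b), take a disjoint copy $S'\subseteq F'$ of $S\subseteq F$, with first index $1'$. Let $\nu'_0$ be the law of $x_{S',a}$ given $x_{F'}$, let $\lambda$ be the law of $(x_{S,a},x_{S',a})$ given $x_{F\cup F'}$, and let $m=x_{11'}$. The differences $H(s,t)-H(s,2t)$ and $H(2s,2t)-H(2s,2t+1)$ are as small as we like. So, by \eqref{e:info} and \eqref{e:lln}, $\lambda$ has the required properties with probability as close to $1$ as we like. It remains to see that $m$ takes many values. The pair $(x_F,x_{F'})$ takes $O(n^{2t-2})$ values. Each value of $(x_F,x_{F'},m)$ has probability at most $n^{1-2t}$, because together with $g_1$ it determines all the $g_i$ with $i\in F\cup F'$. Hence, outside an event of arbitrarily small probability, each value of $m$ has probability $O(1/n)$ given $(x_F,x_{F'})$. This proves the claim.

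By saturation, one array $\xi=x_{F^*}$ satisfies (a) and (b) for all $\eta=2^{-j}$ with $j\geq2$. Let $\cV$ be a hyperfinite set with a map to $\Omega^{S^*}$ sending the uniform measure to $\nu$. Take the fibres so large that every coupling of $\nu$ with itself is induced by a permutation, up to an infinitesimal error. Put $\pos(u)=u_1$ and $\kappa=\kappa_{S^*}$. As $u_i\approx\xi_{i1}u_1$ for all $i$, this is a labelled space.

Fix one of the elements $m_0$ in (b). For any other $m$, glue $\lambda_{m_0}$ and $\lambda_m$ along their second coordinates, after correcting the marginals. By (a), we can lift the result to a coupling of $\nu$ with itself. We obtain a permutation $\sigma$ such that $\ell(\sigma)$ is at most an absolute multiple of $\eta$ and $h(\sigma)\approx mm_0^{-1}$. We conclude by \eqref{e:val}.
\end{proof}

Fix this labelled space. Extend $\omega_1*\omega_2*\omega_3=[\omega_1\omega_2\omega_3]$ trilinearly to measures on $\Omega$, and put
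\begin{align*}
\kappa_3(u,v)&=\E_{y,y'}\,\kappa(u,y)*\kappa(y,y')*\kappa(y',v),\\
\dd_\kappa(\sigma,\tau)&=\E_{u,v}\|\kappa_3(\sigma u,v)-\kappa_3(\tau u,v)\|_1.
\end{align*}
Then $\dd_\kappa$ is a right-invariant pseudometric, and left multiplication by $\tau$ changes it by at most $6\ell(\tau)$. The measure $\kappa_3(u,v)$ is supported near $\pos(u)^{-1}\pos(v)$. So $\dd_\kappa(\sigma,\tau)<1$ implies $h(\sigma)\approx h(\tau)$ for $\sigma,\tau\in\cS_{1/10}$.

\begin{lem}\label{l:tb}
For every standard $\theta>0$, there are standard $\eps>0$ and $q$ such that, for every ball $B\subseteq G$ of radius $\Lambda r/4$, the set $\{\sigma\in\cS_\eps:h(\sigma)\in B\}$ is covered by $q$ balls of radius $\theta$ for $\dd_\kappa$.
\end{lem}

\begin{proof}
By \eqref{e:val}, it is enough to consider the $\sigma$ with $h(\sigma)\approx g$ for a fixed $g\in X^4$. Call $y$ \emph{good} for $\sigma$ if $\pos(\sigma y)\approx g\pos(y)$. Up to a mean error $\eps$, the measure $\kappa_3(\sigma u,v)$ is the average over $y,y'$ of
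\[\kappa(u,y)*\kappa(\sigma y,y')*\kappa(y',v).\]
For good $y$, this is supported on the at most $k$ points of $\Omega$ near $\pos(u)^{-1}g^{-1}\pos(v)$. Sample $m$ independent pairs $(y_i,y_i')$, with $m$ large in terms of $k$ and $\theta$, and take $\eps$ small in terms of $m$. For each $\sigma$, with probability at least $1/2$, all the $y_i$ are good and the empirical average is within mean distance $\theta/4$ of $\kappa_3(\sigma u,v)$. Given a $\theta$-separated family, some sample works for half of its members. For these members, the $m$ measures $\kappa(\sigma y_i,y_i')$ lie in fixed simplices of dimension less than $k$, and any two members differ by more than $\theta/2$ in one of them. This bounds the size of the family.
\end{proof}

\section{Rough groups}\label{s:rough}

We now isolate the structure used in the rest of the proof. Let $L_0$ be a standard local Lie group, identified by the exponential map with a ball in its Lie algebra $\fl_0=(\R^D,c_0)$. Let $\bG$ be a local group with a surjective homomorphism $\pi\colon\bG\to L_0$, such that a product is defined whenever the product of the images is. A \emph{neighbourhood} is a subset of $\bG$ containing the preimage of a neighbourhood of $0$. Let $Z\ni1$ be a hyperfinite set with a map $z\mapsto\bar z$ onto a neighbourhood. Write $x\sim y$ for $\bar x=\bar y$, and put $\cE=\{z:z\sim1\}$. We call these data a \emph{rough group} if the following hold.
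\begin{enumerate}[label={(R\arabic*)}, wide]
\item The map $z\mapsto\pi(\bar z)$ is the standard part of an internal map $\phi_0$. We write $Z_\rho=\{z:|\phi_0(z)|\leq\rho\}$.
\item The relation $\bar x\bar y=\bar z$ is $\bigvee$-internal, and the classes of $\sim$ are countable.
\item There are a Euclidean space $W$ and a map $w\colon\cE\to W$ such that bounded sets have finite preimages, $W$ is within bounded distance of $w(\cE)$, and $w(x)+w(y)-w(z)$ is bounded on $\mathcal T\cap\cE^3$ for every internal set $\mathcal T$ of triples with $\bar x\bar y=\bar z$.
\item There is a continuous local homomorphism $\Ad\colon L_0\to\mathrm{GL}(W)$ such that $w(geg^{-1})=\Ad(\pi g)w(e)+O(1)$, uniformly for $e\in\cE$ and $g\in Z_\rho$ with $\rho$ small.
\end{enumerate}

In (R4), and from now on, we use that the product and the inverse lift to internal operations on $Z_\rho$ for small standard $\rho$. For $x\sim y$, put $w(x,y)=w(x^{-1}y)$. Internal subsets of $\cE$ are finite. Hence $w(x,y)$ is bounded on every internal subset of $\sim$. In other words, an identity of $\bG$ holds for any internal family of lifts \emph{up to bounded error}. In particular, $w(x,z)=w(x,y)+w(y,z)+O(1)$. Conversely, for standard $s$, the relation ``$x\sim y$ and $|w(x,y)|\leq s$'' is internal and has bounded valence. For large $s$ it generates $\sim$. Translations are boundedly many to one. Uniformly in $x$, the map $y\mapsto w(x,y)$ sends the class of $x$ onto a coarsely dense subset of $W$, with boundedly many points over each unit ball.

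We use two facts on locally compact groups. One with a bi-invariant metric has an open subgroup $W\times K$, with $W$ a vector group and $K$ compact \cite[Theorem 2.13]{GM}. A locally compact local group is locally isomorphic to a locally compact group \cite{vdDG}; so, by the Gleason--Yamabe theorem, it is locally a Lie group modulo an arbitrarily small compact normal subgroup.

\begin{prop}\label{p:rough}
There are a rough group with $|Z|=O(n)$ and an internal map $h\colon Z\to X^4$ with the following properties.
\begin{enumerate}[label={\textnormal{(\alph*)}}, wide]
\item If $\bar x\bar y=\bar z$, then $\dd(h(x)h(y),h(z))/r$ is finite.
\item A ball of radius $\Lambda r/4$ contains $h(z)$ for only boundedly many $z$.
\item Over every neighbourhood there is an internal set $A\subseteq Z$ with $|A|\gtrsim n$ such that every point of $X^2$ is near one of finitely many left translates of $h(A)$, and also near one of finitely many right translates. Moreover, for all $x,y\in A$ there is $z\in Z$ with $\bar z=\bar x\bar y$ and $h(z)\approx h(x)h(y)$.
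\end{enumerate}
\end{prop}

\begin{proof}
\emph{The errors.} Let $\cS$ be the group of permutations with $\ell$ infinitesimal. On $\cS$, the pseudometric $\st\dd_\kappa$ is bi-invariant. The associated metric group is complete by saturation, and its ball of radius $1/2$ is compact by Lemma \ref{l:tb}. So it has an open subgroup $W\times K$. Choose $\theta_0<1/4$ such that the closed ball of radius $\theta_0$ lies in this subgroup. Replacing $K$ by an open subgroup, we may assume that this ball generates $W\times K$. By compactness, there is $\theta<\theta_0/10$ such that the ball of radius $\theta_0+10\theta$ still lies in $W\times K$. Let $\cN_0\leq\cS$ be the preimage of $W\times K$, and $w\colon\cN_0\to W$ the projection.

Cover the ball of radius $\theta_0+6\theta$ of $\cS$ by finitely many balls of radius $\theta/2$ with centres in $\cN_0$. By saturation, if the standard number $\eps<\theta/100$ is small enough, every $\sigma\in\cS_\eps$ with $\dd_\kappa(\sigma,1)\leq\theta_0+5\theta$ is within $2\theta/3$ of $\cN_0$. We also take $\eps$ small enough for Lemma \ref{l:tb} with radius $\theta/3$. Put
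\[\cN=\{\sigma\in\cS_{\eps/2}:\st\dd_\kappa(\sigma,e)<\theta\text{ for some }e\in\cN_0\}.\]
This is $\bigvee$-internal, as $W\times K$ is separable. Right multiplication by $\cN_0$ preserves $\dd_\kappa$ and changes $\ell$ only infinitesimally. Therefore
\begin{equation}\label{e:gap}
\text{every $\sigma\in\cS_{\eps/2}$ within $\theta_0+4\theta$ of $\cN_0$ lies in $\cN$.}
\end{equation}
It follows that $\cN$ is closed under inverses, and under products that stay in $\cS_{\eps/2}$. Let $\tau\in\cS_{\eps/10}$. By \eqref{e:gap}, conjugation by $\tau$ sends the generators of $\cN_0$ into $\cN$. It sends all of $\cN_0$ into $\cS_{\eps/2}$, hence into $\cN$ by induction on word length. By \eqref{e:gap} again, it sends an element of $\cN$ into $\cN$ whenever the result lies in $\cS_{\eps/2}$. So $\bG_1=\cS_{\eps/20}/\cN$ is a local group.

Put $\cD=\cS_{\eps/100}$, and let $Z\ni 1$ be a maximal $\theta$-separated subset of $\cD$. Lemma \ref{l:tb} gives $|Z|=O(n)$, (b) and (R2). The generators of $\cN_0$ satisfy $h\approx1$, which gives (a). Extend $w$ to $\cN$ by taking its value at a point of $\cN_0$ within distance $\theta$. Then (R3) holds, because the projection $W\times K\to W$ is a proper surjective homomorphism and the ball of radius $10\theta$ is compact in $W\times K$. For $g\in\cS_{\eps/20}$, the map $e\mapsto w(geg^{-1})$ is additive up to an error which is bounded uniformly in $g$. By Hyers' lemma, it equals $\Ad(g)w(e)+O(1)$ for a unique linear map $\Ad(g)$. Thus $\Ad$ is a bounded local homomorphism on $\bG_1$, and it is a uniform limit of internal maps.

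\emph{The Lie model.} Call $B\subseteq\bG_1$ \emph{thick} if $\cD$ has a finite internal partition such that $P^{-1}P$ maps into $B$ for every cell $P$. Let $\eps'\leq\eps/100$ be standard, and let $Y_{\eps'}$ be the image of $\cS_{\eps'}$. By Lemma \ref{l:many}, $\cS_{\eps'/4}$ has $\gtrsim n$ points at mutual distance at least $1$, while $\cD^3$ is covered by $O(n)$ balls of radius $\theta$. By Ruzsa's covering argument, finitely many translates of $\cS_{\eps'/2}$ cover $\cD^2$ up to distance $3\theta$. Hence $Y_{\eps'}$ is thick, and the notion of thickness does not change if $\cD$ is replaced by $\cD^2$. So small thick sets are closed under finite intersections and under conjugation by elements of $\cD$. The sets $\{\|\Ad-1\|<\eps'\}$ are thick too.

Consider the filter generated by these two families of sets and their iterated conjugates. Each member $B$ is thick and contains $B'^3$ for a symmetric member $B'$. If finitely many translates $fB'$ cover the image of $\cD$, then all the $\cD$-conjugates of $\bigcap_ffB'f^{-1}$ lie in $B$. So we can choose symmetric members $B_j$ with
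\[B_{j+1}^2\subseteq B_j,\qquad B_{j+1}^{\cD}\subseteq B_j,\qquad B_j\subseteq Y_{\eps/100}\cap\{\|\Ad-1\|<2^{-j}\}.\]
They define a topology of local group on $\bG_1/\bigcap_jB_j$. The image of $\cD$ is a neighbourhood of $1$. It is compact, because a nested sequence of cells of the associated partitions has a common point by saturation. Dividing by a small compact normal subgroup and shrinking, we get $\pi\colon\bG\to L_0$. The continuous homomorphism $\Ad$ kills small subgroups, which gives (R4). The partitions show that $\pi$ is a uniform limit of internal step functions. We shrink $Z$ to a union of cells which lies over $\bG$ and contains all the points over a smaller neighbourhood. Then (R1) holds by saturation.

\emph{Proof of} (c). Take $j$ such that $B_j$ lies in the given neighbourhood. By Lemma \ref{l:many}, some cell for $B_j$ meets $\cS_{\eps/400}$ in a set $P$ with $\Nn_r(h(P))\gtrsim n$. Let $A$ be the set of points of $Z$ within $\theta$ of $P^{-1}P$. Then $|A|\gtrsim n$. Since $X^2h(P)^{-1}\subseteq X^6$, Ruzsa's argument in $G$ covers $X^2$, up to $\approx$, by finitely many left translates of $h(P)^{-1}h(P)$. Taking inverses gives right translates. Finally, if $x$ and $y$ are within $\theta$ of $\sigma,\tau\in P^{-1}P$, take for $z$ a point within $\theta$ of $\sigma\tau\in\cD$.
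\end{proof}

\section{Lie algebras over the valuation ring}\label{s:alg}

Over the valuation ring $\OO$, finitely generated torsion-free modules are free, and finitely presented modules are direct sums of modules $\OO/\delta\OO$. A \emph{lattice} is a Lie algebra over $\OO$ which is free of finite rank. The next lemma is what allows us to trade an approximate Jacobi identity for extra dimensions.

\begin{lem}\label{l:lift}
Every Lie algebra $\fg$ over $\OO$ which is finitely presented as a module is a quotient of a lattice.
\end{lem}

\begin{proof}
Put $P_m=\Q[x_1,\ldots,x_m]$. Call an ideal of $\OO[x_1,\ldots,x_m]$ \emph{cofinite} if the quotient is a finitely generated $\OO$-module; equivalently, if it contains a monic polynomial in each single variable. For an $\OO$-module $N$, let $D_m(N)$ be the $P_m$-module of $\OO$-linear maps $\OO[x_1,\ldots,x_m]\to N$ which vanish on some cofinite ideal. The quotient by $m$ such monic polynomials is free, so the functor $D_m$ is exact.

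We claim that $D_m=D_m(\OO)$ is an injective $P_m$-module. This is clear for $m=0$. Let $I\neq0$ be an ideal of $P_m$ and $\varphi\colon I\to D_m$ a homomorphism. After a linear change of variables, $I$ contains a polynomial $f$ which is monic in $x_m$. View elements of $D_m$ as sequences in $D_{m-1}$. The equation $fu=\varphi(f)$ is a linear recurrence. Its solution with zero initial terms lies in $D_m$: it is killed by every polynomial in $x_1,\ldots,x_{m-1}$ that kills $\varphi(f)$, and by a polynomial which is monic in $x_m$. Subtracting the map $i\mapsto iu$, we may assume that $\varphi(f)=0$. Then $\varphi$ factors through $I/(f)$ and takes values in the kernel of $f$. This kernel is $\Hom_{P_{m-1}}(P_m/(f),D_{m-1})$, which is injective over $P_m/(f)$ by induction. So $\varphi$ extends to $P_m$, proving the claim.

There are a finitely generated $\Q$-subalgebra $S\subseteq\OO$ and a Lie algebra $\mathfrak G$ over $S$, finitely generated as a module, with $\mathfrak G\otimes_S\OO=\fg$. Write $S$ as a quotient of $P_m$, with $x_i\mapsto s_i$. We have a surjection $\mathfrak G\otimes_\Q\OO\to\fg$ of Lie algebras over $\OO$, which kills the multiples of each $x_i-s_i$. Write $\fg=\bigoplus_j\OO/\delta_j\OO$. The $j$-th coordinate of this surjection defines an element of $\Hom_{P_m}(\mathfrak G,D_m(\OO/\delta_j\OO))$. By the claim, the surjection $D_m\to D_m(\OO/\delta_j\OO)$ splits, since its kernel is $0$ or isomorphic to $D_m$. So each coordinate lifts to an $\OO$-linear map $\mathfrak G\otimes_\Q\OO\to\OO$, and one cofinite ideal $J$ kills all these lifts.

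The Lie algebra $(\mathfrak G\otimes_\Q\OO)/J(\mathfrak G\otimes_\Q\OO)$ is a finitely generated $\OO$-module and maps onto $\fg$. Its torsion submodule is an ideal. The lifts vanish on it, so it maps to zero in $\fg$. The quotient by the torsion is the required lattice.
\end{proof}

\begin{fact}[Hochschild \cite{Hoc}]
Let $\fl$ be a finite-dimensional Lie algebra over a field of characteristic zero and $M$ a finite-dimensional module. If a cohomology class of positive degree with coefficients in $M$ vanishes on a Levi subalgebra, then it vanishes in some finite-dimensional module containing $M$.
\end{fact}

\begin{lem}\label{l:efface}
Let $\fl$ be a lattice and $a$ a $3$-cocycle of $\fl$ with values in $\OO$. Suppose that the restriction of $a$ to a Levi subalgebra of $\fl\otimes\K$ is a coboundary. Then, there is a surjection of lattices $q\colon\fl'\to\fl$ such that $q^*a$ is the coboundary of a cochain with values in $\OO$.
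\end{lem}

\begin{proof}
By the Fact, $a=\partial\omega$ in a finite-dimensional module $M'\supseteq\K$. Let $x\in\fl$. The eigenvalues of $\ad x$ in $\K[\sqrt{-1}]$ are finite. So the sum of the generalised eigenspaces of $x$ in $M'$ with finite eigenvalues, and the sum of the others, are complementary submodules. The first one contains $\K$, and we may project onto it. Doing this for each element of a basis of $\fl$, we may assume that each basis element acts integrally over $\OO$. By the Poincar\'e--Birkhoff--Witt theorem, the $\fl$-submodule $M$ generated over $\OO$ by $1\in\K$ and the values of $\omega$ is finitely generated over $\OO$.

Modulo $\OO$, the cochain $\omega$ is a cocycle. It defines an extension $\fg$ of $\fl$ by $M/\OO$. By Lemma \ref{l:lift}, there is a surjection $(q,\bar\tau)\colon\fl'\to\fg$ from a lattice, where $\bar\tau\colon\fl'\to M/\OO$ satisfies $\partial\bar\tau=-q^*\omega$. Lift $\bar\tau$ to a linear map $\tau\colon\fl'\to M$. Then $q^*\omega+\partial\tau$ takes values in $\OO$, and its coboundary is $q^*a$.
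\end{proof}

Now let $c$ be an alternating bracket on $\K^D$ of norm at most $1$, not assumed to satisfy the Jacobi identity. Its \emph{Jacobi vectors} are the values of the Jacobiator on triples of basis vectors $e_i$. By an \emph{ideal} for $c$ we mean an $\OO$-submodule $\fa\subseteq\OO^D$ which contains the Jacobi vectors and satisfies $c(\OO^D,\fa)\subseteq\fa$. Let $u*v$ be given by Dynkin's form of the Campbell--Hausdorff series. For a hyperfinite set $\Sigma$ of vectors of norm at most $1$, let $E(c,\Sigma)$ be the symmetric convex hull of the vectors
\[\ad e_{i_1}\cdots\ad e_{i_j}(v),\qquad j\leq D^2,\quad\text{$v\in\Sigma$ or $v$ a Jacobi vector.}\]

\begin{lem}\label{l:bch}
The module $\OO E(c,\Sigma)$ is free of finite rank, and it is the least ideal containing $\Sigma$. There is a standard $\rho_0>0$, depending only on $D$, such that, for every ideal $\fa$, the operation $*$ makes the ball of radius $\rho_0$ modulo $\fa$ into a local group, denoted by $\exp(c,\fa)$.
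\end{lem}

\begin{proof}
Write $E=E(c,\Sigma)$. Freeness follows from John's ellipsoid theorem. In a word of length $D^2+1$ we can exchange two adjacent letters, at the cost of shorter words applied to $v$ or to Jacobi vectors. After sorting, some letter occurs more than $D$ times in a row, and the Cayley--Hamilton theorem shortens the word. Hence $c(e_i,E)\subseteq C_DE$, where $C_D$ depends only on $D$. This proves the first assertion.

It follows that a bracket monomial of degree $m$ in vectors of norm at most $\rho$ and one further vector of $E$ lies in $(C'_D\rho)^mE$. So $*$ respects congruence modulo $\fa$ on a ball of uniform radius. Next, the usual proof of the Dynkin--Specht--Wever lemma rewrites a monomial of degree $m$, using at most $C^m$ Jacobi identities, in a form that depends only on its image in the free Lie algebra. The associator of $*$ vanishes in the free Lie algebra. So its part of degree $m$ is a combination of monomials containing one Jacobiator, with coefficients of total size at most $C^m$ for another absolute $C$. On a ball of uniform radius, the associator therefore lies in $\OO E(c,\emptyset)\subseteq\fa$.
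\end{proof}

The same estimates show that, near $0$, changing $c$ by a bracket with values in $\fa$ does not change $\exp(c,\fa)$. We also note that every term of the series for the associator involves all three variables.

\section{Minimal charts}\label{s:charts}

Fix a rough group, and choose the norm of $\fl_0$ so that $\|c_0\|\leq1/2$. A \emph{chart} is a triple $(c,\fa,\phi)$, where $c$ is an alternating bracket with $\st c=c_0$, where $\fa\subseteq\fm^D$ is an ideal for $c$, and where $\phi\colon Z\to\K^D$ is an internal map with $\st\phi=\pi$ which induces a homomorphism from some neighbourhood in $\bG$ to $\exp(c,\fa)$.

\begin{lem}\label{l:minimal}
There is a chart $(c,\fe,\phi)$ such that $\fe$ is finitely generated and no chart has an ideal strictly contained in $\fe$.
\end{lem}

\begin{proof}
Fix a standard $\rho$ such that $100\rho<\rho_0$ and $\bar Z$ contains the preimage of the ball of radius $100\rho$.

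First, any chart can be redefined, with the same $c$ and $\fa$, so that it is a homomorphism over the ball of radius $2\rho$. Indeed, write $z\sim z_1\cdots z_m$ internally, with $m$ standard and large and with partial products following the segment from $0$ to $\pi(z)$. Send $z$ to $\phi(z_1)*\cdots*\phi(z_m)$. To check a relation $\bar x\bar y=\bar z$, fill the corresponding loop in $L_0$ by a finely triangulated disc in the ball of radius $10\rho$, and lift the interior vertices to $\bG$. Each small triangle is a relation respected by $\phi$. All the partial products stay in the domain of $\exp(c,\fa)$, since $\st\phi=\pi$. So the relation is respected.

Let $\mathcal T$ be the internal set of triples in $Z_\rho$ of the form $(x,y,xy)$, or of the form $(1,x,y)$ with $x\sim y$ and $|w(x,y)|\leq s$, for a large standard $s$. Let $\mathcal P$ be the internally compact set of pairs $(c,\phi)$, with $\phi\colon Z_\rho\to\K^D$, which are uniformly within $\rho/10$ of $(c_0,\phi_0)$. For such a pair, put
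\[E=E\big(c,\{\phi(x)*\phi(y)-\phi(z):(x,y,z)\in\mathcal T\}\big).\]
The set $E$ depends continuously on $(c,\phi)$. So we can choose a pair which minimises $\dim E$ and, subject to this, the volume of $E$ in its span. Put $\fe=\OO E$. Then $\phi$ induces a homomorphism to $\exp(c,\fe)$ over the open ball of radius $\rho$.

We now correct the standard parts. Let $\mathrm{pr}$ be the projection modulo the real subspace $\st\fe$. The map $F=\mathrm{pr}\circ\st\phi$ is a local homomorphism to the Lie group with Lie algebra $(\R^D/\st\fe,\st c)$. If $m|\pi(g)|<\rho$, then $mF(g)=F(g^m)$, so $|F(g)-\mathrm{pr}\,\pi(g)|\leq\rho/10m$. Therefore $F$ factors continuously through $\pi$, by a homomorphism of Lie algebras within $1/10$ of $\mathrm{pr}$. Lift this homomorphism to a linear map $A$ of $\R^D$ with $\|A-1\|\leq1/10$, and transport $c$, $\phi$, $E$ and $\fe$ by $A^{-1}$. This changes the volume by a bounded factor. Now $\st c\equiv c_0$ and $\st\phi\equiv\pi$ modulo $\st\fe$. Adding internal corrections with values in $\fe$, we make these congruences into equalities near the identity; elsewhere we put $\phi=\phi_0$. Then $(c,\fe\cap\fm^D,\phi)$ is a chart.

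Any chart with ideal $\fa\subsetneq\fe$ gives, by the first paragraph, a point of $\mathcal P$ whose set $E'$ satisfies $\OO E'\subseteq\fa$. Then either $\dim E'<\dim E$, or the ratio of the volumes is infinitesimal. This contradicts minimality. In particular, $\fe\cap\fm^D=\fe$, and the lemma follows.
\end{proof}

Fix such a chart, with $\fe=\OO E$. The real vector space $V=\fe/\fm\fe$ is an $\fl_0$-module. Write $\langle v\rangle$ for the class of $v\in\fe$. Internal subsets of $\fe$ lie in a standard multiple of $E$, and $c(\fe,\fe)\subseteq\fm\fe$. So $e\mapsto\langle\phi(e)\rangle$ is additive on $\cE$ up to a bounded error. By Hyers' lemma, there is a linear map $T\colon W\to V$ with $\langle\phi(e)\rangle=Tw(e)+O(1)$. Conjugating $e$ shows that $TW$ is a submodule. Near the identity, uniformly for $x\sim y$, we have
\begin{equation}\label{e:T}
\langle\phi(y)-\phi(x)\rangle=J(\pi x)\,Tw(x,y)+O(1),
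\end{equation}
where $J(u)$, the derivative of left translation, is an invertible power series in $\ad u$.

\begin{prop}\label{p:onto}
The map $T$ is surjective.
\end{prop}

\begin{proof}
Suppose otherwise. Let $\fe_1\subsetneq\fe$ be the preimage of $TW$, and put $V_1=\fe/\fe_1$. We will construct a chart with ideal $\fe_1$, contradicting Lemma \ref{l:minimal}. We work throughout in a small neighbourhood.

\emph{Step 1: we may assume that $\phi(x)-\phi(y)\in\fe_1$ whenever $x\sim y$.} Let $S$ be an internal projection of $\K\fe$, preserving $\fe$, whose reduction to $V$ has kernel $TW$. By \eqref{e:T}, there is a standard $C$ with $S(\phi(y)-\phi(x))\in CE$ for all $x\sim y$. For standard $R$, add to $\phi(x)$ the mean of $S(\phi(y)-\phi(x))$ over the set
\[B_R(x)=\{y\sim x:|w(x,y)|\leq R\}.\]
If $w(x,x')$ is bounded, then $|B_R(x)\mathbin{\triangle}B_R(x')|=O(|B_R(x)|/R)$, because these sets are uniform nets in Euclidean balls. So the new map differs from $\phi$ by an element of $CE$, and its values at $x$ and $x'$ differ by $O(1/R)$ in $V_1$. By saturation, there is an internal map, within $CE$ of $\phi$, for which this difference is zero on an internal relation generating $\sim$.

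\emph{Step 2: an invariant measure.} Let $N$ be the preimage of a small open ball. Let $\nu$ be the Loeb counting measure on $Z_\rho\supseteq N$, restricted to measurable unions of classes. Translations are boundedly many to one. So $\nu(gY)\leq C\nu(Y)$ uniformly in $g$, and every neighbourhood has positive measure. For $Y\subseteq N$, put
\[\mu(Y)=\sup\sum_i\nu(g_iY_i\cap N),\]
over all finite measurable partitions $Y=\bigsqcup Y_i$ into unions of classes and all $g_i$. This is a locally left-invariant measure with $\nu\leq\mu\leq C\nu$. Its density has an internal lifting. So integration against $\mu$ is the standard part of an internal weighted sum. Inversion gives a locally right-invariant measure $\mu'$.

\emph{Step 3: averaging.} We compute modulo $\fe_1$, which contains $\fm\fe$. The group $V_1$ acts by $v*u$ simply transitively on each class modulo $\fe$. By the series in the proof of Lemma \ref{l:bch},
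\[(u*v)*u'\equiv a(\st u,\st v,\st u')*(u*(v*u')),\]
where $a$ is a standard analytic function with values in $V_1$. It vanishes if one of its arguments is zero, and it vanishes identically if the Jacobi vectors lie in $\fe_1$. By Step 1, the equation
\[\phi(x)*\phi(y)\equiv\beta(x,y)*\phi(xy)\]
defines a local $2$-cochain $\beta$ of $\bG$ with values in $V_1$. It is the standard part of a bounded internal function, and $\partial\beta=-a\circ\pi$. Replacing $\phi$ by $\gamma*\phi$ adds $\partial\gamma$ to $\beta$.

Let $\chi$ be a smooth bump function of $\pi$, with small support and $\int\chi\,d\mu=1$. Put $\gamma(x)=\int\beta(x,z)\chi(z)\,d\mu(z)$. Integrating the equation for $\partial\beta$ in the last variable, we find that $b=\beta-\partial\gamma$ is given by
\[b(x,y)=\int\beta(x,z)\big(\chi(y^{-1}z)-\chi(z)\big)\,d\mu(z)+\int a(x,y,z)\chi(z)\,d\mu(z).\]
So $b(x,y)$ is a smooth function of $\pi(y)$, uniformly in $x$. The equation $\partial b=-a$ reads
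\[b(y,z)=x^{-1}\cdot\big(b(xy,z)-b(x,yz)+b(x,y)-a(x,y,z)\big).\]
Integrate it against $\chi(x)\,d\mu'(x)$, and substitute $xy^{-1}$ for $x$ in the first term. This shows that $b$ is a smooth function of $(\pi(y),\pi(z))$. Since $\gamma$ is the standard part of an internal function, we may assume that $\beta=b$. Subtracting a constant, we may also assume that $b(0,\cdot)=b(\cdot,0)=0$.

\emph{Step 4: changing the bracket.} Let $\omega$ be an alternating bracket with values in $\fe$. Replacing $c$ by $c+\omega$ adds to $b$ a smooth function whose term of lowest order is $\frac12\omega(u,v)$. So we can choose $\omega$ to make the bilinear term of $b$ symmetric. Now take the totally antisymmetric part of the trilinear term of $\partial b=-a$. On the left we get a multiple of the Lie algebra coboundary of the antisymmetrised bilinear term of $b$, which is zero. On the right we get a non-zero multiple of the Jacobiator of the new bracket, modulo $\fe_1$. Hence $\fe_1$ is an ideal for the new bracket, and $a=0$.

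Thus $b$ is a smooth local cocycle. It defines an extension of $L_0$ by $V_1$ whose Lie algebra is a semidirect product. The extension therefore splits locally, so $b$ is the coboundary of a smooth function. Correcting $\phi$ by this function gives a chart with ideal $\fe_1$.
\end{proof}

By Proposition \ref{p:onto} and \eqref{e:T}, there are standard $R$ and $\rho>0$ such that $\phi$ induces a homomorphism on $Z_{10\rho}$ and
\begin{equation}\label{e:move}
\text{for all $z\in Z_{2\rho}$ and $v\in\fe$ there is $z'\sim z$ with $\phi(z')\in\phi(z)+v+RE$.}
\end{equation}
In particular, the kernel $\bH$ of the chart is the image of the internal set
\[H=\{z\in Z_\rho:\phi(z)\in RE\}.\]
It is a normal subgroup contained in $\ker\pi$. Increasing $R$, we may assume that $w(\cE\cap H)$ is at bounded Hausdorff distance from $\ker T$.

\section{Central circles}\label{s:circles}

We keep the notation of the previous section, and we write $\T=\K/{}^*\mathbb Z$.

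\begin{prop}\label{p:circle}
Suppose that $\ker T\neq0$. Then, there are an infinitesimal $\delta>0$, a non-zero $w_0\in W$ and an internal Borel map $\Phi\colon\T\to H$ such that $\bar\Phi$ is a homomorphism with kernel $\OO\delta$, its image is central in a neighbourhood, and $w(\Phi(t\delta))=\st(t)w_0+O(1)$ uniformly for $t\in\OO$.
\end{prop}

\begin{proof}
Lift the product and the inverse of $\bH$, and conjugation by small elements, to internal operations with values in $H$. Join $x,y\in H$ by an edge if $x\sim y$ and $|w(x,y)|\leq s$, where $s$ is a large standard number. Let $d$ be the internal graph distance, $A$ the component of $1$, and $|y|=d(1,y)$. For $x\sim y$ in $H$, the vector $w(x,y)$ is within bounded distance of $\ker T$, and
\begin{equation}\label{e:graph}
|w(x,y)|/2s-1\leq d(x,y)\leq2|w(x,y)|/s+2.
\end{equation}
By (R4), elements of $H$ act trivially on $W$. So left and right translations by $H$, and conjugation by small elements, multiply $d$ by at most $6$. Put $M=10^4$.

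\emph{Step 1: two estimates.} For every standard $\eps>0$, there is a neighbourhood such that, for all $g$ in it,
\begin{equation}\label{e:comm}
d(y^g,y)\leq\eps|y|+O(1)\qquad(y\in A).
\end{equation}
Indeed, move $y$ along a geodesic from $1$, by $m$ edges at a time, with $m$ standard. When $y$ is multiplied by $e\in\cE$, the element $y^gy^{-1}$ is multiplied by $y(e^ge^{-1})y^{-1}$, whose image in $W$ is $(\Ad(\pi g)^{-1}-1)w(e)+O(1)$. The error does not depend on $m$. Taking $m$ large, \eqref{e:comm} follows from \eqref{e:graph} by internal induction. In particular, it holds for all $g\in H$ and every standard $\eps$.

Next, there is an internal map $\mathrm{rt}\colon A\to A$ with
\begin{equation}\label{e:root}
\mathrm{rt}(x)^M\sim x,\qquad|\mathrm{rt}(x)|\leq10|x|/M+O(1).
\end{equation}
Start with $y=1$, and fix a large standard $m$. While $d(y^M,x)\geq m$, let $x'$ be the $m$-th vertex of a geodesic from $y^M$ to $x$, and choose $e\in\cE\cap H$ with $w(e)=w(y^M,x')/M+O(1)$. By (R4), $d((ye)^M,x')$ is bounded independently of $m$. So replacing $y$ by $ye$ decreases $d(y^M,x)$ by at least $m/2$, and moves $y$ by at most $5m/M$. This proves \eqref{e:root}.

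\emph{Step 2: the critical scale.} By \eqref{e:graph}, there is a standard $s_1$ such that $|y^M|\geq10|y|$ whenever $|y|\geq s_1$ is standard. The set $A$ is hyperfinite and has infinite diameter, so the inequality fails somewhere. Let $\Theta$ be the least value of $|y|\geq s_1$ for which it fails. Then $\Theta$ is infinite, and
\begin{equation}\label{e:trap}
|y|<\Theta\quad\Longrightarrow\quad|y|\leq|y^M|/10+s_1.
\end{equation}

We claim that every $y$ with $|y|=O(\Theta)$ is central in $\bH$. Choose $g\in H$ maximising $f=|[g,y]|$, and put $z=[g,y]$. By \eqref{e:comm}, $f<\Theta$. Up to bounded error, $[g^M,y]$ is the product of the $M$ conjugates $z^{g^i}$ with $i<M$. By \eqref{e:comm} with $\eps$ small, it is within $f+O(1)$ of $z^M$. Thus $|z^M|\leq2f+O(1)$, and \eqref{e:trap} gives $f=O(1)$. This proves the claim. All the elements of $A$ considered below have length $O(\Theta)$.

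Take $y$ with $|y|=\Theta$ and $|y^M|<10\Theta$, and put $y'=\mathrm{rt}(y^M)$. Then $|y'|\leq\Theta/100+O(1)$. So $u=yy'^{-1}$ satisfies $u^M\sim1$ and $u\not\sim1$.

\emph{Step 3: a one-parameter subgroup.} Put $v=\mathrm{rt}^j(u)$, with $j$ standard and large. We define $\Phi(t)$ for $t\in[0,1)$ with a hyperfinite expansion in base $M$, by recursion on the number of digits. Put $\Phi(0)=1$ and, for non-zero arguments,
\[\Phi\big((a+t)/M\big)=\mathrm{rt}\big(v^a\Phi(t)\big)\qquad(a=0,\ldots,M-1).\]
By \eqref{e:root}, $|\Phi(t)|\leq C_M|v|+O(1)$, where $C_M$ depends only on $M$. Extend $\Phi$ to finite arguments by $\Phi(a+t)=v^a\Phi(t)$ for $a\in\mathbb Z$. By centrality, $\Phi(t)^M\sim\Phi(Mt)$. For $t,t'\in[0,1)$, consider the defect $\Phi(t)\Phi(t')\Phi(t+t')^{-1}$. It has length less than $\Theta$ if $j$ is large. Up to bounded error, its $M$-th power is another such defect. Applying \eqref{e:trap} to a defect of maximal length, we see that all the defects are bounded. So $\bar\Phi$ is a homomorphism.

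By \eqref{e:root}, $|\Phi|$ is bounded on $[0,M^{-i}]$ for some hyperinteger $i$. Truncating at the $i$-th digit, we extend $\bar\Phi$ to a homomorphism on $\OO$. It satisfies $\bar\Phi(M^j)=\bar u\neq1$ and $\bar\Phi(M^{j+1})=1$.

\emph{Step 4: the kernel.} Let $s_2$ be a large standard number, and let $\delta$ be the largest power of $1/M$ such that $|\Phi|\leq s_2$ on $[0,\delta]$. It is infinitesimal, because $u\not\sim1$. The map $t\mapsto w(\Phi(t\delta))$ on $\OO$ is additive up to an error independent of $s_2$. So it equals $\st(t)w_0+O(1)$, with an error independent of $s_2$. The maximality of $\delta$ forces $w_0\neq0$.

Suppose that $\Phi(t)\sim1$ with $0<t\leq1$. By \eqref{e:trap}, the lengths $|\Phi(t/M^i)|$ have a common standard bound, for all internal $i\geq0$. If $t/\delta$ were infinite, then $t/(M^i\delta)$ would take arbitrarily large finite values, contradicting $w_0\neq0$. So the kernel meets $[-1,1]$ in $\OO\delta$. As it contains $M^{j+1}$, it is $\tau\mathbb Z+\OO\delta$ for a standard rational $\tau>0$. We rescale so that $\tau=1$.

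Finally, let $g$ be small. By \eqref{e:comm}, all the commutators $[g,\Phi(t)]$ have length less than $\Theta$. Since $\Phi(t)$ and $\Phi(t)^g$ are central in $\bH$, we have $[g,\Phi(t)]^M\sim[g,\Phi(Mt)]$. Applying \eqref{e:trap} to the longest of them shows that they are all bounded.
\end{proof}

\begin{lem}\label{l:quotient}
In the situation of Proposition \ref{p:circle}, the quotient of a small neighbourhood by $\bar\Phi(\T)$ is a rough group, with the same $L_0$, with a hyperfinite set $Z'\subseteq Z$, and with $W/\R w_0$ in place of $W$.
\end{lem}

\begin{proof}
Call $x,y\in Z_\rho$ related if $y\sim x\Phi(t)$ and $|w(x\Phi(t),y)|\leq s$ for some $t$, or conversely. Here $s$ is standard and large. Let $Z'\ni1$ be a maximal internal set of pairwise unrelated points. If $x,x'\in Z'$ and $x\Phi(t)=x'\Phi(t')$, then $x=x'$. So each new class injects into an old one, which gives (R2). For $e$ in the new class of $1$, choose $t$ with $e\Phi(t)\in\cE$, and let $w'(e)$ be the image of $w(e\Phi(t))$ in $W/\R w_0$. Another choice of $t$ changes $w(e\Phi(t))$ by an element of $\R w_0+O(1)$, and every multiple of $w_0$ can be obtained in this way. Hence (R3) descends to $w'$. So does (R4), because $\Ad$ fixes $w_0$ by centrality.
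\end{proof}

\section{Extensions of Lie groups}\label{s:ext}

All the Lie groups in this section are internal, second countable and of standard dimension. A left-invariant Riemannian metric is \emph{tame} if its structure constants in an orthonormal basis are finite. Then the $\OO$-span of this basis is a lattice, and every lattice arises in this way. In a simply connected group with a tame metric, the exponential map is injective on a ball of standard radius \cite{LT}. The curvature is bounded, so balls of small standard radius are convex.

A \emph{frame} is a proper homomorphism $p\colon\Gamma\to L$ of Lie groups with tame metrics such that $L$ is simply connected, $\|dp\|$ is finite, and every point of $L$ is infinitely close to $p(\Gamma)$. We write $\fl$ for the lattice of $L$, identify small balls of $L$ and $\fl$, and let $U_\sigma$ be the preimage of the closed ball of radius $\sigma$. For small standard $\sigma$ and $\sigma'$, the set $U_\sigma$ is compact and is covered by boundedly many translates of $U_{\sigma'}$.

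If $\fl'\to\fl$ is a surjection of lattices, let $L'\to L$ be the corresponding map of simply connected groups. Then $\Gamma'=\Gamma\times_LL'\to L'$ is again a frame, with the metric induced from the product. We call it a \emph{cover} of the given frame.

\begin{lem}\label{l:nilp}
In a frame, $N=p(\Gamma)^\circ$ is normal in $L$, the group $L/N$ is nilpotent, and $p(\Gamma)\backslash L$ carries an $L$-invariant probability measure.
\end{lem}

\begin{proof}
The logarithms of the small elements of $p(\Gamma)$ span the Lie algebra of $L$, and they normalise the Lie algebra of $N$. So $N$ is normal. The group $L/N$ is simply connected and has a tame metric. The image of $\Gamma$ in it is discrete and cocompact, which gives the measure. Suppose that $L/N\neq1$, and let $\gamma$ be a shortest non-trivial element of this image. Its commutator with any small element of the image is shorter, hence trivial. So $\log\gamma$ is central. Dividing by the line that it spans, we get another discrete image with the same density property, and we conclude by induction on the dimension.
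\end{proof}

\begin{lem}\label{l:global}
Let $p\colon\Gamma\to L$ be a frame and $\widetilde U\to U_\sigma$ an internal local extension by a group $F$ which is hyperfinite or equal to $\T$. Suppose that, for some section, the action and the factor set are Borel, and are smooth near the identity of $\Gamma$. Then, after decreasing the standard number $\sigma$, this is the restriction of an extension of Lie groups $1\to F\to\widetilde\Gamma\to\Gamma\to1$.
\end{lem}

\begin{proof}
The whole argument is internal. Let $\mathcal X$ be the nerve of the cover of $L$ by the convex balls of a small standard radius centred at the points $p(g)$, indexed by $g\in\Gamma$. It is homotopy equivalent to $L$. Since $\pi_1(L)=\pi_2(L)=0$, it is simply connected and has trivial $H^2$ with any constant coefficients.

For each edge $(g,g')$, conjugation by a lift of $g^{-1}g'$ defines an outer automorphism of $F$, compatibly with the triangles. By simple connectivity, there are automorphisms $a_g$ of $F$ and lifts $\theta(g,g')\in\widetilde U$ of $g^{-1}g'$ which act on $F$ as $a_g^{-1}a_{g'}$. The elements
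\[a_g\big(\theta(g,g')\theta(g',g'')\theta(g,g'')^{-1}\big)\]
form a $2$-cocycle of $\mathcal X$ with values in the centre of $F$. It is a coboundary. So we may assume that $\theta(g,g')\theta(g',g'')=\theta(g,g'')$ on all triangles.

Let $\widetilde\Gamma$ be the group generated by the elements of $\widetilde U$ which lie over edges at $1$, subject to the relations of $\widetilde U$ which lie over triangles. The image of $F$ is normal, and the quotient is $\Gamma$ because $\mathcal X$ is simply connected. If $u\in\widetilde U$ lies over $g^{-1}g'$, put $(g,f)\cdot u=(g',\theta(g,g')^{-1}fu)$. This defines an action of $\widetilde\Gamma$ on $\Gamma\times F$, in which $F$ acts freely. So $F$ embeds in $\widetilde\Gamma$.

The part of $\widetilde U$ over a small enough neighbourhood of $1$ is a local Lie group. Conjugation by a generator of $\widetilde\Gamma$ is a Borel local homomorphism of it, hence smooth. So this local structure makes $\widetilde\Gamma$ a Lie group.
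\end{proof}

\begin{lem}\label{l:three}
Let $p\colon\Gamma\to L$ be a frame and $\alpha$ an internal Borel local $3$-cocycle on $U_\sigma$, with values in $\OO$, which vanishes near the identity of $\Gamma$. Then, there are a cover of the frame and a standard $\sigma'>0$ such that, on $U'_{\sigma'}$, the pullback of $\alpha$ is the coboundary of an internal Borel cochain with values in $\OO$.
\end{lem}

\begin{proof}
Call an internal form on $L$ \emph{finite} if its left-invariant derivatives of each standard order are bounded.

\emph{Step 1: passing to forms.} Let $\mathcal C^{i,j}$ consist of the internal Borel $\Gamma$-equivariant rules that assign a $j$-form on a ball around $p(g_0)$ to each tuple $(g_0,\ldots,g_i)$ with nearby images in $L$, the forms being uniformly finite. The radii involved are standard, and we may decrease them finitely many times. The simplicial and exterior differentials make this a double complex. In the direction of $j$ it resolves the bounded Borel local cochains of $\Gamma$, by the radial homotopy centred at $p(g_0)$.

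In the direction of $i$ it resolves the finite $\Gamma$-invariant forms on $L$. To see this, take a standard bump function $\chi$ with small support and a left Haar measure on $\Gamma$, and put
\[\chi_g(x)=\chi(p(g)^{-1}x)\Big/\int\chi(p(g')^{-1}x)\,dg'.\]
The derivatives of $\chi_g(x)$ in $x$ have bounded integrals in $g$, by the covering property of the sets $U_\sigma$. A contracting homotopy sends $\theta$ to $\int\theta(g,g_0,\ldots)\chi_g\,dg$.

So $\alpha$ is cohomologous in the total complex to a finite closed $\Gamma$-invariant $3$-form $\omega$. This relation pulls back to any cover. It is therefore enough to find a cover on which $\omega$ has a finite invariant primitive.

\emph{Step 2: $\omega=a+d\vartheta$, with $a$ finite, closed and $L$-invariant, and $\vartheta$ finite and $\Gamma$-invariant.} Let $A\omega$ be the average of the right translates of $\omega$ against a standard bump function. Cartan's formula gives $\omega-A\omega=dS\omega$, where $S$ is bounded in the $C^j$ norm for each standard $j$. Also, the derivatives of $A\omega$ of standard order are $O(\|\omega\|_\infty)$. In a left-invariant coframe, the coefficients of $A\omega$ are functions on $p(\Gamma)\backslash L$. Their means for the measure of Lemma \ref{l:nilp} define a left-invariant form $a_1$. It is closed, because left-invariant derivatives have mean zero. As $p(\Gamma)\backslash L$ has infinitesimal diameter, $\omega_1=A\omega-a_1$ and its derivatives of standard order are bounded by infinitesimal multiples of $\|\omega\|_\infty$. Now $\omega=a_1+dS\omega+\omega_1$. We iterate and sum the geometric series.

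\emph{Step 3: Levi subalgebras.} By Lemma \ref{l:nilp}, a Levi subalgebra $\mathfrak s$ of $\fl\otimes\K$ lies in the Lie algebra of $p(\Gamma)$. So it lifts to the Lie algebra of $\Gamma$. Let $S_0\to\Gamma$ be the corresponding homomorphism from a simply connected group. Pull back the relation between $\alpha$ and $\omega$ to the analogous double complex for $S_0$ acting on itself, now with arbitrary internal radii and no finiteness condition. For small radii, $\alpha$ becomes zero. The complex still resolves the invariant forms, by the same homotopy. So the pullback of $\omega$ is the differential of a left-invariant form on $S_0$. The pullback of $\vartheta$ is left-invariant too. Hence $a$ is a coboundary on $\mathfrak s$.

By Lemma \ref{l:efface}, there is a cover on which $a$ has a finite left-invariant primitive. Adding the pullback of $\vartheta$, we get the primitive required in Step 1.
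\end{proof}

\section{Metric structure theorem}\label{s:main}

A \emph{realisation} of a rough group is a frame $p\colon\Gamma\to L$ together with an internal Borel map $\psi\colon U_\sigma\to Z$, for a standard $\sigma>0$, such that $\bar\psi$ is a local homomorphism to $\bG$ and
\begin{enumerate}[label={(L\arabic*)}, wide]
\item the sets $\bar\psi(U_{\sigma'})$, for standard $\sigma'\leq\sigma$, form a base of neighbourhoods,
\item $\bar\psi$ is trivial on a ball of $\Gamma$ of standard radius, and
\item for every standard $\sigma'$ there is a standard $\sigma''$ such that every element of $U_{\sigma''}\cap\ker\bar\psi$ is joined to $1$, inside $U_{\sigma'}$, by a path of finite length.
\end{enumerate}
A realisation pulls back to a realisation on any cover of its frame. For (L3), lift the path using a linear section of $\fl'\to\fl$ in exponential coordinates, and finish with a segment in the kernel of $\fl'\to\fl$.

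\begin{theo}\label{t:real}
Every rough group has a realisation.
\end{theo}

\begin{proof}
We argue by induction on $\dim W$. Take a minimal chart $(c,\fe,\phi)$, with $T$, $R$, $\rho$ and $\bH$ as in Section \ref{s:charts}.

\emph{Case 1: $T$ is injective.} By Lemma \ref{l:lift}, the Lie algebra $\OO^D/\fe$ is a quotient of a lattice $\fl$. Lift the quotient map to a linear map $q\colon\fl\to\OO^D$. It is surjective, since $\fe\subseteq\fm^D$. The ideal $\fk=q^{-1}(\fe)$ is finitely generated, so it is a lattice. Let $L$ be the simply connected group of $\fl$. On a ball of small standard radius, $q$ induces a homomorphism from $L$ to $\exp(c,\fe)$. For a small standard $\sigma$, put
\[\Delta=\{u\in\fl:|u|\leq\sigma,\ q(u)\in\phi(Z_\rho)+\K\fe\}.\]
This is an internal closed set, a hyperfinite union of slices parallel to $\K\fk$.

For every $u\in\Delta$ there is $z\in Z_{2\rho}$ with $q(u)\in\phi(z)+RE$. Indeed, take $z_0\in Z_\rho$ with $q(u)-\phi(z_0)\in\K\fe$, and cut the segment from $\phi(z_0)$ to $q(u)$ into steps belonging to $E$. By \eqref{e:move} and internal induction, every point of the subdivision lies in $\phi(Z_{2\rho})+RE$. It follows that $\Delta$ is a local subgroup of $L$. Since $\pi$ and $q$ are surjective, every point of the ball is infinitely close to $\Delta$.

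Consequently, the local quotient of a smaller ball by $\Delta$, acting on the left, is a compact manifold of infinitesimal diameter. The left-invariant vector fields descend to it, and they integrate to a transitive action of the simply connected group $L$. The stabiliser $\Gamma_0$ of the base point is a closed subgroup which agrees with $\Delta$ on a ball of standard radius. Its Lie algebra is $\K\fk$. With the metric given by $\fk$, the inclusion $\Gamma_0\to L$ is a frame.

Now consider the local group
\[\widetilde U=\{(u,g)\in\Delta\times\bG:q(u)\equiv\phi(g)\bmod\fe\}.\]
By \eqref{e:move}, each element is represented by a pair $(u,z)$ with $q(u)\in\phi(z)+RE$. Since $T$ is injective, \eqref{e:T} shows that two representatives of the same element agree up to bounded error. So $\widetilde U$ and its operations are internal. It is a Borel extension of $\Delta$ by the hyperfinite group $\bH$. Over a ball of $\Gamma_0$ of standard radius, it has the homomorphic section $u\mapsto(u,1)$, which centralises $\bH$. By Lemma \ref{l:global}, it is the restriction of a Lie group $\Gamma$ which is a finite covering of $\Gamma_0$. We pull back the metric, and we let $\psi(u,g)$ be a representative $z$. Conditions (L1) and (L2) are clear. The kernel of $\bar\psi$ consists of the pairs $(u,1)$ with $u\in\fk$, and the paths $t\mapsto(tu,1)$ give (L3).

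\emph{Case 2: $T$ is not injective.} Take $\Phi$ and $\delta$ as in Proposition \ref{p:circle}. By Lemma \ref{l:quotient} and induction, the quotient by $\bar\Phi(\T)$ has a realisation $\psi'\colon U_\sigma\to Z'\subseteq Z$, on a frame $\Gamma\to L$. By (L2), we may assume that $\psi'=1$ on a ball of $\Gamma$ of standard radius. Choose an internal Borel cochain $\beta$ with values in $\T$, vanishing on a smaller standard ball, such that
\[\psi'(g)\psi'(g')\sim\psi'(gg')\Phi(\beta(g,g')).\]
The circle is central and $\ker\bar\Phi=\OO\delta$. So $\partial\beta=\delta\alpha$ in $\T$, where $\alpha$ takes values in $\OO$. As $\delta$ is infinitesimal, $\alpha$ is a cocycle. By Lemma \ref{l:three}, after passing to a cover we may assume that $\alpha=\partial\gamma$ with $\gamma$ bounded. Then $\beta'=\beta-\delta\gamma$ is a local cocycle. It defines a central local extension $\widetilde U=U_\sigma\times_{\beta'}\T$. Since $\beta'\equiv\beta$ modulo $\OO\delta$, the formula
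\[\psi(g,t)=\psi'(g)\Phi(t)\]
induces a local homomorphism $\widetilde U\to\bG$, which satisfies (L1).

On a ball of $\Gamma$ of standard radius, $\beta'/\delta$ is a bounded real Borel cocycle. The computation in Step 3 of Proposition \ref{p:onto}, with Haar measures, writes it as $b+\partial\gamma'$, where $\gamma'$ is bounded and $b$ is smooth with bounded derivatives. After changing the coordinate $t$ by $\delta\gamma'(g)$ over this ball, the group law there is
\[(g,t)(g',t')=(gg',t+t'+\delta\,b(g,g')).\]
So Lemma \ref{l:global} gives a central extension $\widetilde\Gamma$ of $\Gamma$ by $\T$. An orthonormal basis for $\Gamma$, together with $\delta\,\partial/\partial t$, defines a tame metric on $\widetilde\Gamma$, and $\widetilde\Gamma\to L$ is a frame.

A ball of $\widetilde\Gamma$ of small standard radius consists of pairs $(g,t)$ with $\psi'(g)=1$ and $t\in\OO\delta$, which gives (L2). For (L3), let $(g,t)$ be a small element of the kernel. By (L3) for $\psi'$, we can write $g=g_1\cdots g_m$ with $m$ standard, with each $g_i$ in a small standard ball of $\Gamma$, and with small partial products. The product of the $(g_i,0)$ is an element $(g,t')$ of the kernel, joined to $1$ by a path of finite length of the required kind. Then $t-t'\in\OO\delta$, so a path of finite length in the fibre joins $(g,t')$ to $(g,t)$.
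\end{proof}

We record what a realisation gives. Choose $\sigma$ so small that (L3) applies to $U_{100\sigma}$, and put $U=U_\sigma$. Rescale the metric of $\Gamma$ by a standard factor so that $\D_1(1)\subseteq U\cap\ker\bar\psi$. By (L3) and saturation, every internal subset of $U^{10}\cap\ker\bar\psi$ lies in a ball of standard radius. Hence
\begin{equation}\label{e:fibres}
\begin{gathered}
\text{the fibres of $\psi$ on $U^2$ have bounded diameter, and}\\
\text{$\psi$ takes boundedly many values on each unit ball.}
\end{gathered}
\end{equation}
The second assertion holds because the values on a unit ball agree up to bounded error. In the same way, $g^{-1}\D_1(1)g$ lies in a ball of standard radius, uniformly for $g\in U$. The image of $\ker p\subseteq U$ in $\Gamma/\Gamma^\circ$ is an internally finite normal subgroup. The quotient is $p(\Gamma)/p(\Gamma)^\circ$, which is nilpotent of step at most $\dim L$ by Lemma \ref{l:nilp}. Thus $(\Gamma,U)$ is an internal Lie piece of standard complexity. In such a group, a ball of standard radius is covered by boundedly many unit balls. So \eqref{e:fibres} gives $\Nn_1(U)=O(|Z|)$.

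\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that no $C$ works for some $k$. Take a counterexample for each $C\in\N$, and let $(G,X,r)$ be their ultraproduct. Apply Proposition \ref{p:rough} and Theorem \ref{t:real}. We get an internal Lie piece $(\Gamma,U)$ of standard complexity. Put $f=h\circ\psi$.

Proposition \ref{p:rough}(a) and saturation give (1), and also the first half of (2). The second half follows from Proposition \ref{p:rough}(b) and \eqref{e:fibres}. By (L1), $\bar\psi(U)$ contains $\bar A$ for a set $A$ as in Proposition \ref{p:rough}(c). By (a) and saturation, $h(A)$ lies in a bounded multiple of $r$ from $f(U)$, which gives the covering in (3). Choose internally a point of $U$ over each element of $A$. Each unit ball contains the points of only boundedly many elements, so $\Nn_1(U)\gtrsim n$. Also $\Nn_1(U)=O(n)$ and $n\leq\Nn_r(X)\leq kn$.

So the conclusion holds in the ultraproduct with a standard constant. By {\L}o\'s's theorem, it holds with that constant for almost all the counterexamples, a contradiction.
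\end{proof}

\section{Applications}\label{s:app}

We need the main theorem of Gowers and Long for just one absolute value of the parameter $\eta$.

\begin{fact}[{\cite[Theorem 1.9]{GL}}]
For all $\eps,\eta>0$ there is $\eps'>0$ such that the following holds. For a partial Latin square of order $n$ with at least $\eps n^5$ octahedra, there are a bi-invariant metric group $G$, embeddings of the rows, of the columns and of the labels as $1$-separated subsets of $G$, and a set of at least $\eps'n^2$ cells $(a,b)$ for which $\dd(ab,a\circ b)\leq\eta$.
\end{fact}

The next lemma is a routine metric version of the Balog--Szemer\'edi--Gowers theorem; compare \cite{Tao}.

\begin{lem}\label{l:bsg}
Consider an internal instance of the Fact, with $\eps$ standard and $\eta$ a small absolute constant. Then, there are a symmetric set $X$, an absolute multiple $r$ of $\eta$ with $\Lambda r<1/2$, and $a_0,b_0\in G$ such that
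\[\Nn_r(X^9)=O(n),\qquad\Nn_{\Lambda r}(X)\gtrsim n,\]
and $\gtrsim n^2$ of the cells $(a,b)$ satisfy $a\in a_0X$ and $b\in\D_r(X^2)b_0$.
\end{lem}

\begin{proof}
Say that two elements are \emph{close} if their distance is at most an absolute multiple of $\eta$. We use the following count. Suppose that each element of a set $Y$ is close to a product of $j+1$ letters from a fixed set of size $O(n)$, in $\gtrsim n^j$ ways. Then every element of $Y$ is close to one of $O(n)$ points.

Discard the rows with few cells, so that each remaining row has $\gtrsim n$ cells. By \cite[Corollary 6.20]{TV}, there are sets $A'$ of rows and $B'$ of columns, of size $\gtrsim n$, such that every $a\in A'$ and $b\in B'$ are joined by $\gtrsim n^2$ paths of length three in the graph of cells. Each path makes $ab$ close to $c_1c_2^{-1}c_3$, for a different triple of labels. So the count applies to $A'B'$. Since $aa'^{-1}=(ab)(a'b)^{-1}$ for every $b\in B'$, it also applies to $A'A'^{-1}$.

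By Cauchy--Schwarz, there are $\gtrsim n^3$ quadruples in $A'$ with $a_1a_2^{-1}$ close to $a_3a_4^{-1}$; equivalently, with $a_3^{-1}a_1$ close to $a_4^{-1}a_2$. Let $X$ be the set of elements of $A'^{-1}A'$ which are close to $a^{-1}a'$ for at least $c_1n$ pairs in $A'$, where $c_1>0$ is standard and small. This is a symmetric set. No element has more than $n$ such pairs, so $\gtrsim n^2$ pairs satisfy $a^{-1}a'\in X$. Hence, for some $a_0\in A'$, the set $A''=A'\cap a_0X$ has size $\gtrsim n$. In particular, $\Nn_{1/2}(X)\gtrsim n$.

For $x_1,\ldots,x_9\in X$, the element $a_0x_1\cdots x_9a_0^{-1}$ is close to
\[(a_0a_1^{-1})(a_1'a_2^{-1})\cdots(a_9'a_0^{-1})\]
for $\gtrsim n^9$ choices of pairs with $a_i^{-1}a_i'$ close to $x_i$. Round the ten factors to the $O(n)$ points found for $A'A'^{-1}$. By separation, different choices give different words. So $\Nn_r(X^9)=O(n)$ for an absolute multiple $r$ of $\eta$. We take $\eta$ so small that $\Lambda r<1/2$.

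There are $\gtrsim n^2$ cells in the rows of $A''$, so $\gtrsim n^3$ pairs of them share a label. Hence, for some column $b_0$, there are $\gtrsim n^2$ such cells $(a,b)$ which share their label with a cell $(a_1,b_0)$, where $a_1\in A''$. For these, $b$ is close to $a^{-1}a_1b_0\in X^2b_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:latin}]
We first find a Lie piece with $\Nn_1(U)\leq Cn$, a set of $n^2/C$ cells, and maps $f_1,f_2,f_3$ with error at most $C$, each sending at most $C$ elements into any unit ball. As in the proof of Theorem \ref{t:main}, it is enough to do this for an internal square, with some standard $C$.

Take $X$ and $r$ from Lemma \ref{l:bsg}. Apply Proposition \ref{p:rough} and Theorem \ref{t:real}, and let $(\Gamma,U)$ be the resulting Lie piece. Take $A$ as in Proposition \ref{p:rough}(c), with $\bar A^2\subseteq\bar\psi(U)$. By the pigeonhole principle, there are $g_1,g_2\in G$, a set of $\gtrsim n^2$ cells $(a,b)$, and internal choices of $x_a,y_b\in A$ such that
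\[a\approx g_1h(x_a),\qquad b\approx h(y_b)g_2.\]
For each of these cells there is $z\in Z$ with $\bar z=\bar x_a\bar y_b$ and $h(z)\approx g_1^{-1}(a\circ b)g_2^{-1}$. By Proposition \ref{p:rough}(b), only boundedly many $z$ are possible for a given label $c=a\circ b$. Let $z_c$ be the most frequent one, and keep the cells for which it occurs. There are still $\gtrsim n^2$ cells. The maps $a\mapsto x_a$, $b\mapsto y_b$ and $c\mapsto z_c$ are injective, because rows, columns and labels are $1$-separated and $\Lambda r<1/2$.

Choose internally points $f_1(a),f_2(b),f_3(c)\in U$ whose images under $\bar\psi$ are $\bar x_a,\bar y_b,\bar z_c$. The elements $f_3(c)^{-1}f_1(a)f_2(b)$ form an internal subset of $\ker\bar\psi$, so they lie in a ball of standard radius. If two points $f_1(a)$ and $f_1(a')$ are at distance at most $2$, then $x_a$ and $x_{a'}$ agree up to bounded error. So each unit ball receives boundedly many rows, and likewise for columns and labels. This proves the first assertion.

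Now return to the standard setting, and let $b\geq1$ be the parameter in the statement. The curvature of $\Gamma$ is bounded in terms of $\eps$. So a ball of radius $b$ is covered by $C_1^b$ unit balls, with $C_1=C_1(\eps)$. We can therefore colour the rows with at most $CC_1^b$ colours so that rows of the same colour have images at distance more than $b$. Do the same for the columns and for the labels. Keep the cells with the most frequent triple of colours, and increase $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:growth}]
Put $\delta=2^{-m}$. By bi-invariance, $k^8$ translates of $\D_{8\delta}(X)$ cover $X^9$. For $r\geq32\delta$, it follows that $X^9$ is covered by $k^8\Nn_{r/4}(X)$ balls of radius $r/2$. So $\Nn_r(X^9)\leq k^8\Nn_{r/4}(X)$.

Consider the scales $r_j=32\delta(4\Lambda)^j$ which are at most $2^{-m/2}$. For large $m$ there are at least $m/C_2$ of them, with $C_2$ absolute. The product of the ratios $\Nn_{r_j/4}(X)/\Nn_{\Lambda r_j}(X)$ telescopes and is at most $K^m$. So one of the ratios is at most $K^{C_2}$. At that scale, Theorem \ref{t:main} applies with $k^8K^{C_2}$ in place of $k$.
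\end{proof}

\begin{thebibliography}{GMR90}

\bibitem[BGT12]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 115--221.

\bibitem[Car15]{Car} P.~K.~Carolino, \emph{The structure of locally compact approximate groups}, Ph.D. thesis, University of California, Los Angeles, 2015.

\bibitem[CS10]{CS} E.~Croot and O.~Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem[DG10]{vdDG} L.~van den Dries and I.~Goldbring, \emph{Globalizing locally compact local groups}, J. Lie Theory \textbf{20} (2010), 519--524.

\bibitem[Est62]{vE} W.~T.~van Est, \emph{Local and global groups I, II}, Indag. Math. \textbf{24} (1962), 391--425.

\bibitem[GMR90]{GMR} P.~Ghanaat, M.~Min-Oo and E.~A.~Ruh, \emph{Local structure of Riemannian manifolds}, Indiana Univ. Math. J. \textbf{39} (1990), 1305--1312.

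\bibitem[GL20]{GL} W.~T.~Gowers and J.~Long, \emph{Partial associativity and rough approximate groups}, Geom. Funct. Anal. \textbf{30} (2020), 1583--1647. Numbering as in arXiv:1904.08732.

\bibitem[Gre19]{Green} B.~Green, \emph{On a conjecture of Gowers and Long}, arXiv:1911.11866.

\bibitem[GM71]{GM} S.~Grosser and M.~Moskowitz, \emph{Compactness conditions in topological groups}, J. Reine Angew. Math. \textbf{246} (1971), 1--40.

\bibitem[GKR74]{GKR} K.~Grove, H.~Karcher and E.~A.~Ruh, \emph{Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems}, Math. Ann. \textbf{211} (1974), 7--21.

\bibitem[Hoc54]{Hoc} G.~Hochschild, \emph{Cohomology classes of finite type and finite dimensional kernels for Lie algebras}, Amer. J. Math. \textbf{76} (1954), 763--778.

\bibitem[Hru12]{Hru12} E.~Hrushovski, \emph{Stable group theory and approximate subgroups}, J. Amer. Math. Soc. \textbf{25} (2012), 189--243.

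\bibitem[Hru20]{Hru20} E.~Hrushovski, \emph{Beyond the Lascar group}, arXiv:2011.12009.

\bibitem[Hru24]{Hru24} E.~Hrushovski, \emph{Approximate equivalence relations}, arXiv:2406.19513.

\bibitem[HR22]{HR} E.~Hrushovski and A.~Rodr\'{\i}guez Fanlo, \emph{On metric approximate subgroups}, arXiv:2209.01262.

\bibitem[Kaz82]{Kaz} D.~Kazhdan, \emph{On $\varepsilon$-representations}, Israel J. Math. \textbf{43} (1982), 315--323.

\bibitem[LT66]{LT} M.~Lazard and J.~Tits, \emph{Domaines d'injectivit\'e de l'application exponentielle}, Topology \textbf{4} (1966), 315--322.

\bibitem[Obe90]{Obe} U.~Oberst, \emph{Multidimensional constant linear systems}, Acta Appl. Math. \textbf{20} (1990), 1--175.

\bibitem[RT12]{RT} P.~Raghavendra and N.~Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proceedings of SODA 2012, 373--387.

\bibitem[RW22]{RFW} A.~Rodr\'{\i}guez Fanlo and F.~O.~Wagner, \emph{Rough approximate subgroups}, arXiv:2209.03529.

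\bibitem[Sax15]{dS} N.~de Saxc\'e, \emph{A product theorem in simple Lie groups}, Geom. Funct. Anal. \textbf{25} (2015), 915--941.

\bibitem[Tao08]{Tao} T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008), 547--594.

\bibitem[TV06]{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
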